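\documentclass{amsart}

\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem*{mainthm}{Theorem~\ref{thm:main}}
\newtheorem*{corethm}{Theorem~\ref{thm:core}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\lk}{\operatorname{lk}}

\title{A universal polynomial bound on Reidemeister moves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Reidemeister move, arc presentation, triangulation, geodesic net}
\subjclass[2020]{57K10, 57K32, 57Q15}

\begin{document}

\begin{abstract}
We prove that there is a single polynomial $p$ such that any two diagrams of the same link, each with at most $n$ crossings and $n$ components, are related by at most $p(n)$ Reidemeister moves. This answers a question of Lackenby. The main step shows that every triangulation of a cusped hyperbolic 3-manifold has a subdivision of polynomial size containing, up to isotopy, the 1-skeleton of a geodesic triangulation of the thick part. We prove this by pulling the edges of the given triangulation tight.
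\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Reidemeister's theorem turns isotopy of links into a combinatorial relation between diagrams, but it does not say how many moves are needed. For the unknot, Hass and Lagarias \cite{HL} gave an exponential bound, and Lackenby \cite{Lac15} gave a polynomial one, building on Dynnikov's work on arc presentations \cite{Dyn}. Quadratically many moves are sometimes necessary \cite{HN}. For arbitrary links, Coward and Lackenby \cite{CL} obtained a tower of exponentials whose height is itself exponential.

Brand, Burton, Dancso, He, Jackson and Licata \cite[\S4.5]{BBD} ask for a polynomial bound, which may depend on the link, for their crossingless diagrams on spines of 3-manifolds. They single out the bound for diagrams with crossings as the chief obstacle. In $S^3$, Lackenby \cite{Lac26} has since found a polynomial bound for each link type. Its degree depends on the length of a hierarchy for the link exterior, and he asks whether one polynomial serves for all links. This paper shows that it does.

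\begin{mainthm}
There is a polynomial $p$ such that any two diagrams of the same link in $S^3$, each with at most $n$ crossings and at most $n$ link components, are related by planar isotopy and at most $p(n)$ Reidemeister moves.
\end{mainthm}

The method of \cite{Lac15,Lac26} simplifies one surface at a time, and each surface raises the degree of the bound. We use this method only a bounded number of times. To do so, we must find in both diagrams the same graph, with a complement that is cut into simple pieces by discs. Hyperbolic geometry provides a candidate, and our second theorem shows that it is present before any moves are made.

\begin{corethm}
Let $N$ be a compact orientable 3-manifold with non-empty boundary, whose interior is hyperbolic of finite volume. Every triangulation of $N$ has a subdivision of universally polynomial size which contains, up to isotopy, a regular neighbourhood of the 1-skeleton of a fixed geodesic triangulation of the thick part.
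\end{corethm}

Straightening the triangles of a triangulation bounds their area, but it is only a homotopy; this is how Cooper \cite{Coo} bounds volume. We need an isotopy. We minimise the length of the 1-skeleton in its isotopy class, and show that the limit determines a $\CAT(-1)$ space in which every edge is a geodesic. The construction is related to shrinkwrapping \cite{CG,Som}, where the obstacles are given geodesics, and to minimal carrier graphs \cite{Whi}, where length is minimised in a homotopy class. The regularity of the limit is a form of a theorem of Allard and Almgren \cite{AA}.

Section~\ref{sec:def} sets up the bookkeeping, using a theorem of King \cite{Kin}. Section~\ref{sec:arc} extends the simplification procedure of \cite{Dyn,Lac15} from links to graphs. Section~\ref{sec:tight} proves Theorem~\ref{thm:core}, and Section~\ref{sec:main} proves Theorem~\ref{thm:main}.

\section{Definitions}\label{sec:def}

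Throughout, a quantity is \emph{polynomial} if it is bounded by a polynomial in $n$ whose degree and coefficients are absolute constants. A statement with polynomial hypotheses and a polynomial conclusion asserts that the output is bounded by a universal polynomial in the input. We only ever chain together a bounded number of such statements. We regard $S^3$ as the boundary of a 4-simplex, and homeomorphisms of $S^3$ are PL and preserve orientation.

\begin{definition}
Consider complexes with polynomially many simplices. A subpolyhedron of such a complex is \emph{small} if it is a subcomplex of a linear subdivision with polynomially many simplices. An embedding of a small polyhedron into such a complex is \emph{small} if it maps each simplex of some such subdivision affinely into a simplex.
\end{definition}

No condition is placed on the coordinates of vertices. We use the following elementary facts freely.
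\begin{enumerate}
\item[(S1)] Unions of polynomially many small polyhedra are small, as are regular neighbourhoods and closures of complements of small polyhedra. Images, inverses and composites of two small embeddings are small.
\item[(S2)] By Steinitz's theorem, a small 2-sphere or disc has a small homeomorphism to the standard one. Hence a small homeomorphism between the boundaries of small discs has a small extension. A graph with polynomially many edges in a small disc can be made small by an isotopy fixing the boundary.
\item[(S3)] Suppose that a homeomorphism between 3-manifolds is small on a union of triangles and tetrahedra with connected vertex links. After an isotopy relative to this union, it is small on a regular neighbourhood. This follows from (S2) by coning in dual cells.
\end{enumerate}

Identify one facet $\Delta$ of $S^3$ with a tetrahedron in $\R^3$. As in \cite{CL}, Alexander's trick converts homeomorphisms into moves.

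\begin{lemma}\label{lem:alex}
If a small homeomorphism $h$ of $S^3$ carries a small link $L\subset\operatorname{int}\Delta$ to $L'\subset\operatorname{int}\Delta$, then generic projections of $L$ and $L'$ are related by polynomially many Reidemeister moves.
\end{lemma}

\begin{proof}
Choose $o\in\operatorname{int}\Delta$ with $h(o)\in\operatorname{int}\Delta$ and $h$ affine near $o$. Let $L_t$ be the image of $L$ under the homothety with centre $o$ and ratio $t\in(0,1]$. The links $h(L_t)$ sweep out a 2-dimensional set, so they miss a tiny simplex outside $\Delta$. The complement of this simplex embeds in $\R^3$, by a map of bounded size which is the identity on $\Delta$.

We obtain an isotopy in $\R^3$ from $L'$ to an orientation-preserving affine image of $L$. It has polynomially many stages, in each of which polynomially many vertices move linearly. Boundedly many further stages undo the affine map. After a generic perturbation, each Reidemeister move involves at most three segments, and it occurs at a root of a non-zero polynomial of bounded degree determined by those segments.
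\end{proof}

\begin{definition}
Two small links in $S^3$ are \emph{close} if, after they are moved into $\Delta$ by small homeomorphisms, their projections are related by polynomially many Reidemeister moves.
\end{definition}

By Lemma~\ref{lem:alex}, the choice of homeomorphisms does not matter. We also need a three-dimensional version of (S2).

\begin{lemma}[Ball Lemma]\label{lem:ball}
Let $B\subset\R^3$ be a 3-ball with a cell decomposition whose second barycentric subdivision has polynomial size. Suppose that the 1-skeleton $\Theta$ of the decomposition is ambient isotopic to a union of polynomially many segments. Then $B$, triangulated by this subdivision, has a small homeomorphism to a tetrahedron.
\end{lemma}

In particular this applies to every small ball in $S^3$. By coning, a small homeomorphism between the boundaries of two such balls has a small extension.

\begin{proof}
Add a cone on $\partial B$ to obtain a triangulation $T$ of the 3-sphere. Push the 1-skeleton of $T$ radially out of the 3-cells and the cone, and then out of the thickened 2-cells. It becomes a small graph in an abstract regular neighbourhood of $\Theta$. Position $\Theta$ in $\R^3$ with polynomially many critical points of the height, so that all edges leave each vertex upwards. The embedding of the neighbourhood may twist along edges and braid at vertices, but both can be done monotonically in height. So the 1-skeleton of $T$ has a position with polynomially many critical points.

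King \cite[Theorem~1.6 and Lemma~2.2]{Kin} proves the following. If a triangulation of $S^3$ has $t$ tetrahedra and its 1-skeleton has $c$ critical points, vertices included, then $O(t^2c^2)$ expansions turn it into the boundary $T'$ of a convex 4-polytope. An expansion is the inverse of an edge contraction, so it splits one 3-cell of the dual complex along a disc. By convexity, $T'$ has a small homeomorphism to $S^3$.

Let $B_0$ be a dual 3-cell of $T$, subdivided by the dual complex of $T'$. The successive splittings give a nested family of balls in $B_0$. Push their boundaries inwards to disjoint small spheres. These cut $B_0$ into a collar, copies of dual cells of $T'$, and regular neighbourhoods of three discs with a common boundary. By (S2) and (S3), each piece has a small homeomorphism to a tetrahedron with at most two smaller tetrahedra removed. The gluing maps become small orientation-preserving homeomorphisms of the boundary of a tetrahedron. Each can be absorbed in a collar at polynomial cost: cone it, and delete a simplex on which the cone is affine. The pieces now fit together by affine maps, so their sizes add. Thus $B_0$ has a small homeomorphism to a tetrahedron.

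By (S2) and coning, $T$ has a small homeomorphism to $T'$, and hence to $S^3$. Deleting a tiny conical neighbourhood of the cone point proves the lemma.
\end{proof}

\section{Arc presentations of graphs}\label{sec:arc}

A small curve may bound only discs of exponential size \cite{HST}. In this section we show that such discs, and certain annuli, become small after polynomially many moves. The strategy is that of \cite{Lac15}. We need it for graphs, with bounds independent of the graph, so we give a full proof.

Let $P\subset S^3$ be a small compact 3-dimensional submanifold with irreducible exterior $E$, and let $L\subset P$ be a small link.

\begin{definition}\label{def:cutting}
A \emph{cutting system} is a properly embedded surface in $E$, with small boundary, of one of the following kinds.
\begin{enumerate}
\item[(D)] A union of discs.
\item[(A)] In each of several Seifert fibred components of $E$, with boundary tori $\partial_0,\dots,\partial_r$, a family of $r$ vertical annuli joining $\partial_0$ to $\partial_1,\dots,\partial_r$. Their boundary curves on $\partial_0$ are parallel copies of one curve and are called \emph{roots}.
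\item[(K)] In each of several components of $E$ that fibre over a disc with two cone points, one vertical annulus separating the two singular fibres.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:simplify}
Given a cutting system, there are a homeomorphism $g$ of $S^3$ and a cutting system $F'$, of the same kind and with the same boundary, such that $g$ is small on $P$, the surface $g(F')$ is small, and $g(L)$ is close to $L$.
\end{theorem}

In case (D), irreducibility lets us take $F'$ to be the given system. The proof occupies the remainder of the section.

\subsection{Surfaces in a book}

Triangulate $P$ with polynomially many simplices, so that its 1-skeleton $G$ contains $L$ and the boundary of the cutting system. We let each family of roots run along a single cycle of $G$. The exterior $X$ of $G$ is irreducible, since it is made from $E$ and some balls by gluing along discs.

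The triangles of $P$ and the cutting system together form a surface in $X$. Let $\mathcal F$ be the class of surfaces with the same boundary that consist of discs and annuli of the same description. The discs are unique up to isotopy. The cores of the annuli are essential in $X$.

Fix the open book of $S^3$ with unknotted binding $B$ and disc pages. An \emph{arc presentation} of $G$ has its vertices on $B$ and each edge in a page of its own. After subdividing edges, a small homeomorphism carries $G$ to an arc presentation of polynomial size. To construct one, project $G$ to a plane and use (S2) to move all vertices and overpasses onto a line. Then lift the overpasses into a third half-plane, and rotate the resulting arcs into distinct pages.

From now on, \emph{page} means a page containing an edge. The pages cut $X$ into balls, called \emph{lenses}, and the components of $B\cap X$ are \emph{intervals}. The common boundary of the surfaces in $\mathcal F$ crosses the pages polynomially often. Such a bound holds uniformly over any changes of arc presentation that preserve the cyclic order of the edges at each vertex and the framing of each edge by its page. All our moves will have this property.

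The \emph{weight} $w(F)$ of a surface is its number of \emph{binding points}, that is, points of $F\cap B$. Let $F\in\mathcal F$ have least weight. By incompressibility and irreducibility, we may assume that $F$ meets the pages in arcs, called \emph{chords}, and the lenses in discs, called \emph{polygons}. No polygon meets an interval twice. Otherwise some polygon would contain two consecutive binding points, and an isotopy across $B$ would remove them. A polygon is \emph{interior} if it misses $\partial X$, and a binding point is \emph{interior} if all its polygons are.

In each page, every outermost region of the complement of the chords touches $\partial X$. So all but polynomially many regions are rectangles between parallel chords. Two polygons are \emph{parallel} if their boundaries cobound an annulus made of such rectangles. The polygons therefore fall into polynomially many \emph{stacks} of parallel polygons. The \emph{type} of a binding point records its interval and the stacks of its polygons. There are polynomially many types, and the points of each type are consecutive on $B$.

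The regions between parallel polygons, the thickened rectangles, and the thickened segments of the intervals between consecutive binding points form an $I$-bundle between adjacent sheets of $F$. We call it the \emph{gap bundle}. Each of its components has a fibre lying in $B$.

\subsection{Closed summands}

Let $A$ be an annulus of fibres of the gap bundle, disjoint from $B$, lying over a simple closed curve. Choose a path in the base which leaves this curve, never returns to it, and ends at a point whose fibre lies in $B$. The fibres over the path form a \emph{strip} for $A$. It has two properties.
\begin{itemize}
\item A long side of the strip cannot cross a component of $\partial A$ at which $A$ meets $F$ from the side containing the strip.
\item If a surface meets the strip in exactly its two long sides and its fibre in $A$, then an isotopy across the strip lowers its weight by two.
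\end{itemize}

\begin{lemma}[Fold Lemma]\label{lem:fold}
The annulus $A$ is not parallel, in $X$ cut along $F$, to an annulus $A'\subset F$.
\end{lemma}

\begin{proof}
Replacing $A'$ by $A$ would be an isotopy, so $w(A')=0$. The long sides of a strip either both stay inside $A'$ or both stay outside it. They end at binding points, so they stay outside. The strip then lowers the weight of $(F-A')\cup A$, a contradiction.
\end{proof}

The numbers of polygons in the stacks satisfy the usual matching equations across the pages. A \emph{closed summand} of $F$ is a non-zero, non-negative integer solution which uses only interior polygons and is bounded above by the solution for $F$. The next argument is adapted from Jaco and Oertel \cite{JO}.

\begin{lemma}\label{lem:summand}
The surface $F$ has no closed summand. Consequently $\log(1+w(F))$ is polynomial.
\end{lemma}

\begin{proof}
Suppose that $F$ is a normal sum $F_1+F_2$ with $F_2$ closed and non-empty. Then $w(F_2)>0$. As $F_2$ is two-sided, each curve of $F_1\cap F_2$ leaves a trace annulus $A$ in the gap bundle. These annuli are disjoint, and their boundaries cut $F$ into patches. Write $\partial A=\gamma\cup\gamma'$. We recover $F_1$ and $F_2$ by \emph{regluing} at every $A$: the patch leaving $\gamma$ on one side of $A$ is joined to the patch leaving $\gamma'$ on the other side.

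If $\gamma$ bounds a disc in $F$, let $D(\gamma)$ be this disc. If $\gamma$ is a core of an annulus of kind (A), let $D(\gamma)$ be the subannulus between $\gamma$ and the root. The curves $\gamma$ and $\gamma'$ fall under the same case, because cores are essential in $X$. We claim that $D(\gamma)$ and $D(\gamma')$ have equal weight and leave $A$ on the same side.

Unless $D(\gamma')\subset D(\gamma)$, we may replace $D(\gamma')$ by $A$ together with a copy of $D(\gamma)$ pushed off towards $A$. The result lies in $\mathcal F$. So $w(D(\gamma'))\le w(D(\gamma))$ in every case, and equality follows by symmetry.

Suppose that they leave on opposite sides. Name the curves so that one long side of a strip starts into $D(\gamma)$ and the other starts away from $D(\gamma')$. The first then stays in $D(\gamma)$, and the second stays outside $D(\gamma')$. If $D(\gamma')\not\subset D(\gamma)$, the strip lowers the weight of the replacement just described. If $D(\gamma')\subset D(\gamma)$, the annulus between $\gamma$ and $\gamma'$ has weight zero. Its union with $A$ is not a Klein bottle, so $A$ meets $F$ from the same side at both ends. The long sides are then trapped in an annulus with no binding points. Both cases are impossible, which proves the claim.

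In cases (D) and (A), the weight of a patch of $F_2$ is the sum of $\pm w(D(\gamma))$ over its boundary curves. The sign is positive when the patch lies on the side of $D(\gamma)$. By the claim these terms cancel in pairs, giving the contradiction $w(F_2)=0$.

In case (K), the same cancellation shows that $F_2$ contains a patch carrying the core of one of the annuli $F_0$. So regluing along the essential trace curves of $F_0$ produces a closed cycle of subannuli. In the base, $F_0$ is an arc separating the two cone points. Each essential trace annulus is an arc with both ends on the same side of $F_0$. By the Fold Lemma, it encloses one cone point together with a subarc of $F_0$. Regluing at this annulus reverses that subarc.

If no two pairs of ends interlace, these reversals produce no closed cycle. So there are pairs $\{x,x'\}$ and $\{y,y'\}$ with $x<y<x'<y'$ along $F_0$. Regluing at just these two splits off the pieces $[x,y]$ and $[x',y']$ as a closed normal surface, which has positive weight. What remains is an embedded annulus. Modulo two, its arc differs from $F_0$ by two loops that each enclose one cone point, so it still separates the cone points. This contradicts least weight.

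Finally, add equations making the coordinates of all non-interior polygons equal. We have shown that the solution for $F$ is then fundamental. The system has polynomial size, so the standard estimate for Hilbert bases \cite[Lemma~6.1]{HLP} gives the last assertion.
\end{proof}

\subsection{Flat regions}

The following is a combinatorial form of the first-return argument in \cite{Lac15}.

\begin{lemma}[Periodicity Lemma]\label{lem:period}
Let $R=200m^2$, and label the points of $Q=\{1,\dots,R\}^2$ using $m$ labels. Suppose that the points with each label are totally ordered, and that the following holds for all labels $\lambda,\mu$ and each of the four unit vectors $e$.
\begin{enumerate}
\item[$(*)$] Among the points $x$ labelled $\lambda$ with $x+e\in Q$, those for which $x+e$ is labelled $\mu$ are consecutive, and $x\mapsto x+e$ is increasing on them.
\end{enumerate}
Then some quotient group of $\Z^2$ of order at most $R^2$ has a labelling in which every pair of labels on points $x,x+e$ also occurs on points $y,y+e$ of $Q$.
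\end{lemma}

\begin{proof}
\emph{Step 1: A cylinder.} Let $s(x)$ be the next point with the same label as $x$. Suppose that $x+e$ and $s(x)+e$ lie in $Q$ and have the same label. By $(*)$, any point $y$ strictly between them has $y-e\notin Q$. So, for $x$ and $x+e$ in $Q$, the equation $s(x+e)=s(x)+e$ can fail in only four ways:
\begin{itemize}
\item $s(x)$ is undefined, which happens at most $m$ times;
\item $s(x)+e\notin Q$, at most $R$ times;
\item $x+e$ and $s(x)+e$ have different labels, at most $m^2$ times;
\item $s(x+e)-e\notin Q$, at most $R$ times.
\end{itemize}
The rows are thus divided into at most $4R$ runs, along each of which $s(x)-x$ is constant. Fewer than $2R^2/5$ points lie in runs with fewer than $R/10$ points, and the same is true for columns. So some $x$ lies in both a horizontal and a vertical run of at least $R/10$ points.

Put $u=s(x)-x$. By symmetry, assume that $|u_2|\le|u_1|$. The vertical run and its translate by $u$ are opposite sides of a parallelogram. Glue them to form a flat cylinder. Glued lattice points are consecutive in their order, so the cylinder inherits labels and orders satisfying $(*)$. Let $\eta\in[0,h]$ be the vertical height above the bottom of the cylinder, where $h\ge R/10-1$. Its level sets are circles parallel to $u$, and it is 1-Lipschitz along horizontal and vertical segments.

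\emph{Step 2: A torus.} Tile the cylinder by unit cells centred at the lattice points, and let $C=\{1\le\eta\le h-1\}$. Suppose that $z\in C$ lies in the cell of $x$. Let $y$ be the first point after $x$, with the same label, such that $z+y-x\in C$. If it exists, set $v(z)=y-x$.

For each label and each offset $z-x$, the vector $v$ is undefined at no more than one point. So it is undefined on a set of area at most $m$. Call a point $z$ on the side between the cells of $x$ and $x+e$ \emph{exceptional} if $x+e$ and $y+e$ have different labels. By $(*)$, each label and offset give at most $m$ exceptional points. So the exceptional set has length at most $4m^2$.

Whether $z+y-x$ lies in $C$ depends only on $\eta(z)$ and $y-x$. Hence, by $(*)$, neither the existence nor the value of $v$ changes along a generic circle that misses the exceptional set. Since $h-2>4m^2+m$, there is a circle $c$ on which $v$ is defined and constant.

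If $c+v=c$, then translation by $v$ has finite order, yet it moves each point strictly upwards in the order on its label. So $c$ and $c+v$ cobound an annulus. The labels of the cells agree along its two boundary circles, and gluing these gives the required labelled torus.
\end{proof}

The \emph{valence} $d(x)$ of a binding point is the number of its polygons that are not interior bigons. An interior point has valence at least two. Indeed, valence zero would give a sphere in $F$, and the other end of the chord at $x$ cannot change exactly once around the binding.

\begin{lemma}\label{lem:many}
Let $k$ be the number of interior binding points of valence two or three. Then $w(F)/(k+1)$ is polynomial.
\end{lemma}

\begin{proof}
Let $m$ be sixteen times the number of types, and put $R=200m^2$. Call an interior binding point \emph{flat} if it has valence four, its polygons are bigons and quadrilaterals, and at least $2R^2$ points share its type. If $s(\Pi)$ is the number of corners of a polygon $\Pi$, then
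\[
\sum_x\bigl(4-d(x)\bigr)+\sum_\Pi\bigl(4-s(\Pi)\bigr)=4\chi(F)\ge0,
\]
where interior bigons are omitted from the second sum. The positive terms total at most $2k$ plus a polynomial. So the number of points that are not flat is at most $k+1$ times a polynomial.

Collapse the interior bigons to edges, so that $F$ looks like the square grid near each flat point. Suppose that the grid $Q$ can be developed into $F$, not necessarily injectively, using only flat points. Label each $x\in Q$ by its parity, the type of its image, and the assignment of pages to the four directions at $x$. Order the points with a given label by their position on $B$. Reverse this order for odd points, and break ties lexicographically. Parallel chords reverse the order along $B$, and the points of a type are consecutive, so $(*)$ holds.

The torus from the Periodicity Lemma assigns a stack of quadrilaterals to each square and stacks of bigons to each edge, with matching chords. It therefore gives a solution of the matching equations. It uses each stack at most $2R^2$ times, so it is a closed summand, contrary to Lemma~\ref{lem:summand}.

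Hence every flat point is joined to a point that is not flat by a path through flat points, of length at most $2R$, which turns at most once. Only polynomially many such paths end at a given point, and the lemma follows.
\end{proof}

\subsection{Exchange moves}

The move in the next lemma is Dynnikov's \cite{Dyn}. Its use on many sheets at once is Lackenby's \cite{Lac15}.

\begin{lemma}[Exchange Lemma]\label{lem:exchange}
Let $k$ be as above, and let $\nu$ bound the numbers of pages and intervals. Then $G$ is isotopic to an arc presentation of the same size in which some surface in $\mathcal F$ has weight at most $w(F)-k/\nu^3$. The isotopy preserves the cyclic orders and page framings, and it changes the rectangular diagram of $L$ by polynomially many Reidemeister moves.
\end{lemma}

\begin{proof}
Orient $B$. If an interior point $x$ has valence two, its chords end at two points, which we name so that $a,x,b$ are in cyclic order. If it has valence three, we name the ends so that $a,x,b,c$ are in cyclic order. Any two of $a,x,b$ lie on a common polygon, so they lie on different intervals.

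At least $k/\nu^3$ of the chords $xb$ lie in one page and join the same ordered pair of intervals. These chords are nested. From now on $xb$ denotes the innermost one, and $x'b'$ denotes the outermost.

Let $I\subset B$ run from just before $a$ to just after $x$, and let $J$ run from there to just before $b$. An edge \emph{leaves} one of these arcs if it has exactly one end on it. No edge leaves $I$ in a page containing the chord $xa$, and no edge leaves $J$ in a page containing $xb$.

In the case of valence three, each edge in a page containing $xc$ lies on one side of that chord. Rotate the edges on the side of $b$ towards the pages containing $xa$, and the others towards the pages containing $xb$. This is an ambient isotopy that fixes $B$ and those two families of pages. In either case, the book is now divided into two wedges $W_I$ and $W_J$, such that edges leave $I$ only in $W_I$ and leave $J$ only in $W_J$. The chord $x'b'$ leaves $I$ in $W_I$, and we treat it as an extra edge.

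The ends of $I$ are joined by an arc parallel to $xa$ that misses $F\cup G$. Similarly, the ends of $J$ are joined by an arc parallel to $xb$. By a page-preserving isotopy, shrink $I$, the edges with both ends on $I$, and the first arc into a tiny ball, which has that arc as a meridian. Do the same for $J$.

The two meridians miss $F\cup G$. So we may push the balls off the binding, into $W_I$ and $W_J$ respectively, leaving $I\cup J$ disjoint from $F\cup G$. Slide the balls past each other, parallel to $B$ and inside their wedges, and push them back. This interchanges $I$ and $J$, returns every edge to its page, and creates no binding points. Near each vertex the net effect is a translation.

The chord $x'b'$ now cuts off a half-disc that misses $G$. Pushing the binding across it removes all the binding points between $x'$ and $b'$, and there are at least $k/\nu^3$ of these.

The arc presentation of $L$ has undergone at most $\nu^2$ exchange moves, one generalised exchange move, and polynomially many cyclic permutations. Each costs polynomially many Reidemeister moves \cite[Lemmas~2.2--2.4]{Lac15}.
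\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simplify}]
Apply the Exchange Lemma repeatedly, choosing a new least weight surface each time. The size of the presentation and the bound on $\partial F$ do not change. By Lemma~\ref{lem:many}, there is a polynomial quantity $q$ such that each step multiplies the weight by at most $1-1/q$, as long as the weight exceeds $q$. By Lemma~\ref{lem:summand}, the weight is at most $q$ after polynomially many steps.

The final surface has polynomially many polygons, so we may take it to be small. Its discs are isotopic to the original ones. Thus we have a homeomorphism $g$ carrying the edges and triangles of $P$, and a cutting system $F'$, to small polyhedra. By (S2) and the Ball Lemma, we may adjust $g$ to be small on each simplex of $P$.
\end{proof}

\section{Pulling a triangulation tight}\label{sec:tight}

Let $N$ be a compact orientable 3-manifold with non-empty boundary, whose interior $H$ is hyperbolic of finite volume. Fix $\varepsilon$ below the Margulis constant. Remove from $H$ the cusps of the $\varepsilon$-thin part, and those of its tubes that have radius at least one. What remains has injectivity radius bounded below and boundary of bounded geometry. By the argument of J{\o}rgensen and Thurston \cite[\S5.11]{Thu} (see also \cite{KR,Bre}), a slight perturbation $C$ of it is triangulated by $O(\operatorname{vol}H)$ geodesic simplices of bounded diameter.

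We call $C$ the \emph{core}. In this section $G$ is its 1-skeleton and $Z$ is its 2-skeleton. If $N$ is triangulated with $n$ tetrahedra, then $\operatorname{vol}H=O(n)$, so $C$ has $O(n)$ simplices.

\begin{theorem}\label{thm:core}
Let $T$ be a triangulation of $N$ with $n$ tetrahedra. Then the inclusion $C\to N$ is ambient isotopic to an embedding which is small, with respect to $T$, on a regular neighbourhood of $G$.
\end{theorem}

We regard $T$ as a simplicial triangulation of a compact copy of $N$ in $H$, with 1-skeleton $Y$ and 2-skeleton $K$. It is $T$ that we will move. The letter $c$ denotes absolute constants.

\subsection{Geodesic nets}

Give each edge of $Y$ a positive integer multiplicity, to be chosen later. In this subsection and the next, lengths and intersection points of $Y$ are counted with multiplicity. Let $\ell$ be the infimum of the lengths of graphs ambient isotopic to $Y$.

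For a finite geodesic graph $\Gamma\subset H$, let $N(\Gamma)$ be a thin regular neighbourhood, made of a ball $B_x$ around each vertex $x$ and a tube around each edge $e$. We say that $\Gamma$ \emph{carries} $Y$ if $Y\subset\operatorname{int}N(\Gamma)$ and $Y$ crosses each tube in a non-empty family of strands parallel to the edge. Let $k_e$ be their total multiplicity. The tangles in the balls are arbitrary. As $N(\Gamma)$ shrinks, the length of $Y$ can be made to converge to $\sum k_e|e|$.

\begin{lemma}[Net Lemma]\label{lem:net}
After an isotopy, $Y$ is carried by a finite geodesic graph $\Gamma$ with $\sum k_e|e|=\ell$.
\end{lemma}

\begin{proof}
Let $Y_i$ be a minimising sequence. Each $Y_i$ is connected and carries $\pi_1(H)$, so the $Y_i$ stay in a compact set. Pass to a subsequence so that they have a Hausdorff limit and their length measures have a weak limit $\mu$.

Fix a point of $H$, and let $B(r)$ be the ball of radius $r$ about it, for $r$ below the injectivity radius. Put $\theta(r)=\mu(B(r))/r$, and let $k_i(r)$ count the points of $Y_i\cap\partial B(r)$. We can shrink $Y_i\cap B(r)$ towards the centre, leaving radial segments behind. So the length of $Y_i\cap B(r)$ is at most $rk_i(r)+o(1)$, and $\liminf k_i(r)\ge\lceil\theta(r)\rceil$ for almost every $r$. The coarea inequality and Fatou's lemma give
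\[
r\theta(r)-s\theta(s)\ \ge\ \int_s^r\lceil\theta(t)\rceil\,dt\qquad(0<s<r).
\]
Hence $\theta$ is non-decreasing. Let $k$ be its limit at zero. If $k$ were not an integer, or if $\theta>k$ everywhere, the inequality would give $\theta\ge\lfloor k\rfloor+1$, which is absurd. So $\theta$ equals the integer $k$ on some interval $(0,r]$.

The length of $Y_i\cap B(r)$ and its radial variation $\int_0^rk_i$ now both tend to $kr$. Thus the non-radial part of the length tends to zero, and $k_i\to k$ in $L^1$. Given $s>0$ and large $i$, the shell between radii $s$ and $r/2$ lies in a shell of inner radius at least $s/2$ whose boundary spheres have $k_i=k$. The graph $Y_i$ meets this larger shell in at most $2k$ components, whose angular diameters tend to zero. Letting $s\to0$, we see that inside $B(r/2)$ the Hausdorff limit lies on at most $2k$ radii. By compactness, it lies in a finite geodesic graph $\Gamma$.

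For large $i$ we have $Y_i\subset N(\Gamma)$. In each tube, choose a transverse meridian disc whose intersection number $k_e$ with $Y_i$ is least. Stretch a product neighbourhood of this disc over the whole tube. If the balls have radius $\delta$, then $\sum k_e(|e|-2\delta)$ is at most the length of $Y_i$. Only finitely many integer vectors $(k_e)$ arise, so one of them has $\sum k_e|e|\le\ell$. Discard the unused edges and vertices.
\end{proof}

\subsection{The link condition}

Fix $\Gamma$ and $Y$ as in the Net Lemma. Let $\kappa\colon H\to H$ be a smooth map which collapses the balls to the vertices and the tubes to the edges, and which is a homeomorphism from $H-N(\Gamma)$ to $H-\Gamma$.

Crushing the ends of the tubes maps $\partial B_x$ to the unit sphere of directions at $x$. The \emph{angular length} of a path in $\partial B_x$ is the length of its image. A loop of angular length less than $2\pi$ maps into a round disc smaller than a hemisphere. We choose this disc with boundary missing the edge directions, and call its preimage in $\partial B_x$ a \emph{cap} for the loop.

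\begin{lemma}[Short Loop Lemma]\label{lem:short}
Let $\gamma$ be a loop in $\partial B_x-Y$ of angular length less than $2\pi$, with cap $\Omega$. If $\gamma$ is null-homotopic in $B_x-Y$, then it is null-homotopic in $\Omega-Y$.
\end{lemma}

\begin{proof}
Suppose not. Fix a small radius $r$, and realise $Y$ with length arbitrarily close to $\ell$, in such a way that the tangle at $x$ is tiny and its strands run radially out to radius $r$. Strands in a common tube have nearly the same direction. So $\gamma$ becomes a generic polygonal loop in the sphere of directions, of length less than $2\pi-8\eta$. Here $\eta>0$ does not depend on how close the length of $Y$ is to $\ell$.

The loop theorem \cite{Sta} gives a simple loop $\gamma'$ which is essential in $\Omega-Y$ and bounds a disc in $B_x-Y$. We may take $\gamma'$ to have length less than $2\pi-8\eta$ as well. Indeed, at the top of the tower one may choose a simple cycle in the lifted image of $\gamma$, and each cut-and-paste on the way down uses each arc of the loop at most once.

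Let $D\subset\Omega$ be the disc bounded by $\gamma'$. It lies in a hemisphere, so its path metric is $\CAT(1)$. Take two points that bisect $\gamma'$, and let $y$ be the midpoint of the geodesic in $D$ between them. By comparison, all of $\gamma'$, and hence all of $D$, is within distance $\pi/2-2\eta$ of $y$. The disc $D$ contains at least one strand direction. Join $y$ to all these directions by arcs in $D$, disjoint except at $y$, of length less than $\pi/2-\eta$.

The disc bounded by $\gamma'$ in $B_x-Y$ cuts off a part of the tangle, whose strands are exactly those through $D$. Slide this part out along the ray in direction $y$. Let each of its strands follow inside the cone over the corresponding arc. This is an isotopy supported in the cone over $D$. The cone over each arc is a hyperbolic sector of angle less than $\pi/2-\eta$. So each of these strands can be shortened by an amount depending only on $r$ and $\eta$, which contradicts the definition of $\ell$.
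\end{proof}

Let $U$ be the universal cover of $H-Y$. Crush each component of each fibre of the map $U\to H$ induced by $\kappa$. This gives a space $\widehat H$, with the path metric pulled back from $H$.

\begin{lemma}\label{lem:cat}
The space $\widehat H$ is $\CAT(-1)$, and the fibres of $U\to\widehat H$ are simply connected. A push-off of an edge of $Y$, lifted to $U$, projects to a geodesic of $\widehat H$.
\end{lemma}

\begin{proof}
The groups $\pi_1(\kappa^{-1}(y)-Y)$ define a complex of groups over $H$ with fundamental group $\pi_1(H-Y)$. They are trivial off $\Gamma$, free along the edges, and equal to $\pi_1(B_x-Y)$ at the vertices. The edge groups inject into the vertex groups, by the Short Loop Lemma for loops of angular length zero.

A complete complex of groups whose local developments have curvature at most $-1$ is developable, and its simply connected development is $\CAT(-1)$ \cite[III.$\mathcal C$.4.17 and III.$\mathcal G$.2.15]{BH}. Developability means that the local groups inject. So the first two assertions follow once the links in the local developments are known to be $\CAT(1)$.

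The boundary of a punctured disc has infinite order in its fundamental group. Hence the link transverse to an edge of $\Gamma$ is a union of lines. This deals with the edges, and it shows that the link at a vertex $x$ is locally $\CAT(1)$. It remains to exclude closed geodesics of length less than $2\pi$ in that link \cite[II.5.4]{BH}.

Such a geodesic gives a loop in $\partial B_x-Y$ of the same angular length, which is null-homotopic in $B_x-Y$. By the Short Loop Lemma, it lifts to a closed local geodesic in the simply connected development of its cap. Apply gnomonic projection to the cap. This takes great circles to lines and preserves the condition that an angle be at least $\pi$. We obtain a closed local geodesic in the simply connected development of a Euclidean disc, whose links at the branch points are unions of lines. That space is $\CAT(0)$, so this is impossible.

Finally, suppose that an edge of $Y$ passes through $B_x$, entering at $a$ and leaving at $b$, and that its projection makes an angle less than $\pi$ there. Then the pushed-off strand is homotopic in $B_x-Y$ to a path $\beta\subset\partial B_x-Y$ of angular length less than $\pi$. For suitably oriented meridians $m_a$ and $m_b$, the loop $m_a\beta m_b^{-1}\beta^{-1}$ is null-homotopic in $B_x-Y$. It has angular length less than $2\pi$ and is homologically non-trivial in its punctured cap, a contradiction. So the projection is a local geodesic, and hence a geodesic.
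\end{proof}

\subsection{Faces of bounded area}

From now on, lengths and areas in $H-Y$ and $U$ are measured after applying $\kappa$, and without multiplicities.

If a loop in $U$ projects to a loop bounding a Lipschitz disc of area $a$ in $\widehat H$, then it bounds a disc in $U$ of area at most $ca+\epsilon$, for any $\epsilon>0$. To see this, compose the disc with the lift of a map of $H$ that is close to the identity, has an absolute Lipschitz constant, and retracts a very thin neighbourhood of $\Gamma$ onto $\Gamma$. The boundary moves across arbitrarily little area. The part of the disc that was near $\Gamma$ now lies over $\Gamma$ and has no area. It can be lifted cell by cell, since the fibres are simply connected. The rest of the disc lifts uniquely.

In a $\CAT(-1)$ space, Reshetnyak's majorisation theorem \cite{Res} fills a loop with area at most its length. It fills a geodesic triangle with area at most $\pi$, and also at most the length of any side. So we have the following estimates in $U$, up to an arbitrarily small error.
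\begin{enumerate}
\item[(F1)] The boundary of a triangle of $T$ bounds a singular disc of area at most $c$.
\item[(F2)] A loop made of an arc of length $\lambda$ and at most two subarcs of pushed-off edges bounds a singular disc of area at most $c\lambda$.
\end{enumerate}

\begin{lemma}\label{lem:faces}
Let $M\ge10$. The multiplicities and the position of $K$ can be chosen so that:
\begin{enumerate}
\item every triangle has area at most $c$;
\item every triangle of $\partial N$ has area at most $c/M$;
\item every lifted triangle has all but $c/M$ of its area within distance $3M$ of a point of $\widehat H$, called its centre.
\end{enumerate}
\end{lemma}

\begin{proof}
Give the edges in $\partial N$ a large multiplicity $k$, and the other edges multiplicity one. Pushing $\partial N$ a distance $\log k$ into the cusps shows that $\ell=O(\log k)$ as $k\to\infty$, with $T$ fixed. So we may assume that the edges in $\partial N$ have total length at most $1/M$.

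Remove a thin neighbourhood of $Y$ inside $N(\Gamma)$. For each triangle $\sigma$, let $a_\sigma$ be the infimum of the areas of singular discs with the same boundary. Choose discs nearly attaining these infima, and truncate the cusps beyond them. On the resulting compact manifold, choose a Riemannian metric with convex boundary which dominates the pull-back by $\kappa$, and in which the chosen discs have area at most $a_\sigma+1/M$.

By Meeks and Yau \cite{MY}, least area discs for this metric are embedded and pairwise disjoint. The exterior of $Y$ is irreducible, so we may take them as the triangles of $K$. Statements (1) and (2) follow from (F1) and (F2).

For (3), lift $\sigma$ to $U$. There are three points of $\partial\sigma$, one on each side, whose images are within distance one of each other. Let $o$ be one of these images. Smooth the distance from $o$ slightly. By the coarea formula, it has a regular level set on $\sigma$, at some level in $[M,2M]$, of length at most $c/M$. We may assume that this is less than one, since otherwise (3) follows from (1).

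Each arc of the level set then has both ends near the same corner of $\sigma$. So the part of $\sigma$ beyond this level lies in disjoint subdiscs, each cut off by one arc or circle of the level set, to which (F2) applies. Replace these subdiscs using (F2). Since $\sigma$ has area at most $a_\sigma+1/M$, their total area is at most $c/M$, for a larger constant $c$.
\end{proof}

Call a point of $G\cap K$ a \emph{puncture}.

\begin{lemma}\label{lem:position}
After an isotopy, $K$ and $Z$ are in general position, $G$ misses the triangulated copy of $\partial N$, and the following holds. For each tetrahedron $\tau$ of $T$, the components of the graph $Z\cap\partial\tau$ that contain punctures have polynomially many vertices in total, counting both punctures and points of $Y$.
\end{lemma}

\begin{proof}
Cover $C$ by balls of a fixed small radius, divided into boundedly many families, so that the doubled balls in each family are embedded and disjoint. For each family in turn, apply a small random translation in each ball, cut off in the doubled ball. The composite $\Phi$ is uniformly bi-Lipschitz, and $\Phi(x)$ has uniformly bounded density for $x\in C$.

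The length of $G$ and the area of $Z$ are $O(n)$. So the area and coarea formulas give the following estimates in expectation. The graph $\Phi(G)$ meets a surface of area $a$ in $O(na)$ points. The complex $\Phi(Z)$ meets it in length $O(na)$, and meets a path of length $\lambda$ in $O(n\lambda)$ points.

Apply Lemma~\ref{lem:faces} with $M$ a large multiple of $n^2$. By Markov's inequality, there are a generic $\Phi$ and a polynomial quantity $M'$ such that:
\begin{itemize}
\item $\Phi(G)$ meets the triangles in polynomially many points, each within $3M$ of the centre of its triangle, and none on $\partial N$;
\item $\Phi(Z)$ meets the triangles in total length at most $M'$;
\item for each lifted $\tau$, the parts of its edges within $3M+M'$ of the centres of its faces cross $\Phi(Z)$ polynomially often.
\end{itemize}
The last item uses Lemma~\ref{lem:cat}: the edges are geodesics, so these parts have polynomial length.

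Replace $Z$ by the isotopic complex $\kappa^{-1}(\Phi(Z))$. A component of $Z\cap\partial\tau$ that contains a puncture stays within $3M+M'$ of a centre, so the lemma follows.
\end{proof}

\subsection{Tangles in tetrahedra}

The graph $G$ now meets $K$ in few points, but the tangles $G\cap\tau$ could still be complicated. A final minimisation removes this possibility.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Among the positions satisfying Lemma~\ref{lem:position} with a fixed bound, choose one with the fewest punctures. The graph $G$ is connected and carries $\pi_1(H)$. So it lies inside the triangulated copy of $N$, and it is not contained in any ball.

Fix a tetrahedron $\tau$, and let $S$ be a sphere just inside $\partial\tau$. Let $\Lambda_1,\dots,\Lambda_k$ be the components of $Z\cap S$ that meet $G$. The components of $H-Z$ are balls, solid tori and cusps, and they are $\pi_1$-injective in $H$. By the loop theorem, we may therefore surger $S$ repeatedly along discs that miss $Z$, until each resulting sphere either misses $Z$ or is cut by $Z$ into discs. We keep the boundary of each surgery disc off the earlier ones. Then every sphere that arises consists of a subsurface of $S$ and some disjoint discs missing $Z$.

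\emph{No such sphere bounds a ball containing a puncture.} Suppose that $B$ is such a ball. The set $K\cap\partial B$ lies in the surgery discs, so $Z\cap K$ misses $\partial B$. Join these discs by an unknotted tree in $B$ that misses $G$. An isotopy supported in $B$ pushes $K\cap B$ into a thin neighbourhood of the discs and the tree. This removes all punctures in $B$, and it leaves the components of $Z\cap K$ outside $B$ unchanged. That contradicts minimality.

Consider a surgery on a sphere that meets $G$. If the disc lies inside the ball bounded by this sphere, it splits the ball in two. If the disc lies outside, one of the two new spheres bounds a ball on the side that faced $\partial\tau$. Each point of $G\cap S$ is adjacent to a puncture on that side. So this new sphere misses $G$, and so does its ball. The original ball has then only been enlarged by an isotopy supported away from $G$ and the $\Lambda_j$.

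It follows that $(\tau,G\cap\tau)$ is a boundary connected sum of pairs $(B_j,G\cap B_j)$, along discs that miss the $\Lambda_j$. Here $B_j\subset H$ is a ball with $\partial B_j\cap Z=\Lambda_j$. The identification respects the graphs $\Lambda_j$ and the germ of $Z$ along $G$.

The complex $Z$ cuts $B_j$ into cells. Indeed, its triangles are cut along arcs, and its complementary regions are cut along discs into pieces that are simply connected if they lie in $B_j$. This cell decomposition has polynomial size, and its 1-skeleton is $(G\cap B_j)\cup\Lambda_j$. Return $Z$ to its geodesic position and lift $B_j$ to the Klein model. The 1-skeleton then consists of polynomially many straight segments, together with polynomially many disjoint arcs in flat triangles. By the Ball Lemma, $B_j$ has a small homeomorphism to a tetrahedron.

We now use the linear structure of $T$, and move $C$ instead. By (S2), we may make the graphs $\Lambda_j$ small in every triangle, for both adjacent tetrahedra at once. The boundary curves of thin neighbourhoods of the $\Lambda_j$ in $\partial\tau$ bound disjoint discs in $\tau-G$, which cut off copies of the $B_j$. Make these discs small by an isotopy fixing $\partial\tau$.

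By (S2) and the Ball Lemma, each copy of $B_j$ has a small parametrisation extending the given one on $\Lambda_j$. Since $\Lambda_j$ is connected, Alexander's trick shows that this parametrisation is isotopic to the actual one relative to $\Lambda_j$. So after an isotopy in each tetrahedron, the embedding is small on a neighbourhood of $G$ in $Z$. Now apply (S3).
\end{proof}

\section{Sufficiency of polynomially many moves}\label{sec:main}

\begin{theorem}\label{thm:main}
There is a polynomial $p$ such that any two diagrams of the same link in $S^3$, each with at most $n$ crossings and at most $n$ link components, are related by planar isotopy and at most $p(n)$ Reidemeister moves.
\end{theorem}

The proof applies equally to oriented links. We first treat the tori and Seifert pieces of a link exterior.

\subsection{Tori and Seifert pieces}

By Thurston's hyperbolisation theorem, the JSJ tori cut the exterior of a non-split link into hyperbolic and Seifert fibred pieces. A Seifert fibred submanifold of $S^3$ with boundary fibres over a planar surface with at most two cone points \cite[\S3]{Bud}.

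\begin{lemma}\label{lem:tori}
\begin{enumerate}
\item On a small torus in $S^3$, the two slopes that are null-homologous on one of its sides have small representatives. A homeomorphism of $S^3$ that carries it to a small torus can be made small on it by an isotopy supported nearby.
\item A small Seifert fibred submanifold $N\subset S^3$ with incompressible boundary has a fibration whose fibre has a small representative on each boundary torus.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose small curves forming a basis for the homology of the torus. The Seifert form has polynomial entries and rank one, and the two slopes span its left and right kernels. So they have polynomial coordinates. They form a basis which is preserved up to sign by homeomorphisms of $S^3$. The induced map of tori therefore has a polynomial matrix.

(2) For $T^2\times I$ this follows from (1). Otherwise the base has orbifold Euler characteristic $\chi\le-1/6$. On the $i$th boundary torus, let $\mu_i$ be the slope that dies on the side away from $N$, and let $\lambda_i$ be the other slope from (1). Let $\phi_i\in H^1(N)$ be linking number with a copy of $\lambda_i$ pushed out of $N$. These classes form a basis, and Seifert's algorithm shows that they have polynomial Thurston norm. The norm of $\phi_i$ is $|\chi\,\phi_i(f)|$, where $f$ is the fibre. So each $\phi_i(f)$ is polynomial.

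Write $f=a\mu_i+b\lambda_i$. Then $\phi_i(f)=\pm a$, and $\phi_j(f)=b\lk(\lambda_i,\lambda_j)$ for $j\ne i$. This bounds $a$, and it bounds $b$ unless $\lambda_i$ is null-homologous in $N$. In that case either $f=\pm\lambda_i$, or $\lambda_i$ bounds a horizontal surface. A horizontal surface meets every boundary torus, so $N$ is then a torus knot exterior. Either way $b=\pm1$.
\end{proof}

\begin{lemma}\label{lem:jsj}
In the exterior of a small non-split link, the JSJ tori can be isotoped so that each is the union of a small subsurface and a disc.
\end{lemma}

\begin{proof}
Take a small triangulation of the exterior, and make the union $F$ of the tori normal and of least weight. Call a normal disc \emph{inner} if it has a parallel disc on each side. Only polynomially many discs are not inner. It suffices to show that the interior of the union of the inner discs contains no essential curve, since the other discs then contain a spine of each torus.

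Suppose that $\gamma$ is such a curve. On each side it bounds a singular annulus of fibres in the $I$-bundle between parallel discs. Suppose that a fibre of this annulus is homotopic into $F$, relative to its ends, within the adjacent JSJ piece. The same component of the bundle contains an embedded incompressible annulus of fibres, and this annulus is then parallel into $F$. The proof of the Fold Lemma excludes this, with the edges of the triangulation in place of the binding.

So both singular annuli are essential. Both adjacent pieces are therefore Seifert fibred with fibre $\gamma$, which contradicts the minimality of the JSJ decomposition.
\end{proof}

\subsection{Matching two diagrams}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Make both diagrams rectangular, of polynomial size. An arc presentation of a split link can be disconnected by polynomially many moves that preserve its size, and each of these costs polynomially many Reidemeister moves \cite[Theorem~1.4 and \S2]{Lac15}. Apply this at most $n$ times to each diagram. The non-split pieces of a link are unique, so we may assume that the link is non-split.

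Realise the diagrams by small links $L_1$ and $L_2$. We maintain the following data:
\begin{itemize}
\item small submanifolds $P_i\supset L_i$ with irreducible exteriors;
\item a homeomorphism $h$ of $S^3$, small on $P_1$, with $h(P_1)=P_2$ and $h(L_1)=L_2$.
\end{itemize}
Initially $P_i$ is a regular neighbourhood of $L_i$. We can make $h$ small there because the zero framings are small.

Applying Theorem~\ref{thm:simplify} on the two sides replaces each $L_i$ by a close link and replaces $h$ by $g_2hg_1^{-1}$. This preserves the data. In particular, let $F$ be a system of discs with small boundary in the exterior of $P_1$. We may make both $F$ and $h(F)$ small. By (S2) and (S3), we may then add their neighbourhoods to $P_1$ and $P_2$. By the Ball Lemma, we may also add any complementary balls. We call this \emph{absorbing} $F$.

We enlarge the $P_i$ in five steps. Each step treats all the relevant components at once.

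\emph{Step 1: The JSJ tori.} On each side, temporarily add to $P_i$ a neighbourhood of the small subsurfaces from Lemma~\ref{lem:jsj}, and apply Theorem~\ref{thm:simplify} to the remaining discs. The JSJ tori are now small on both sides. By their uniqueness and Lemma~\ref{lem:tori}(1), we may isotope $h$ so that it matches them and is small on them. Add their neighbourhoods to the $P_i$.

\emph{Step 2: The hyperbolic pieces.} Let $N$ be a hyperbolic component of the exterior of $P_1$, with core $C$. Apply Theorem~\ref{thm:core} to $C\subset N$ and to $h(C)\subset h(N)$, using small triangulations of these two manifolds. After isotopies relative to the boundary, a neighbourhood of the 1-skeleton of $C$ is small on both sides, and $h$ is small on it. Add it to the $P_i$. Then absorb the triangles of $C$, together with its tetrahedra. Every remaining component of the exterior is Seifert fibred.

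\emph{Step 3: Pieces with disconnected boundary.} By Lemma~\ref{lem:tori}(2), these pieces contain a cutting system of kind (A). Theorem~\ref{thm:simplify} gives small systems $F_1$ and $F_2$ with $h(\partial F_1)=\partial F_2$.

The two systems may use the roots in different orders. If so, rebuild $F_2$ in a regular neighbourhood of its union with the boundary tori. This neighbourhood is the product of a circle with a planar surface. So any order can be realised using polynomially many parallel copies of the annuli and of pieces of the tori.

In the base of each piece, $h(F_1)$ and $F_2$ are now arc systems with the same ends, each with a single complementary disc. They differ by a homeomorphism of the base fixing the boundary and the cone points. This lifts to a homeomorphism of the piece fixing its boundary, and we compose $h$ with it. After further twists along the boundary tori in the fibre direction, $h$ is isotopic relative to $P_1$ to a map that is small on $F_1$. Add neighbourhoods of the annuli to the $P_i$. Every remaining piece fibres over a disc with at most two cone points.

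\emph{Step 4: Pieces with two singular fibres.} Proceed in the same way with a system of kind (K). If $h(F_1)$ and $F_2$ have the singular fibres on opposite sides, first alter $F_2$ by a half-turn along the boundary torus. This keeps it small. Every remaining piece is a solid torus.

\emph{Step 5: Solid tori.} Their meridians are small by Lemma~\ref{lem:tori}(1). Absorb a meridian disc in each.

Now $P_1=S^3$, so $h$ is small, and Lemma~\ref{lem:alex} shows that the final links are close. Each step increases the size of the data by a universal polynomial and replaces each link by a close one. There are five steps, so the original links are close.
\end{proof}

\begin{remark}
As observed in \cite{Lac26}, a universal polynomial makes a sequence of Reidemeister moves a polynomial-size certificate of link equivalence. We have not computed the degree of $p$, and the proof gives no efficient way to find the moves.
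\end{remark}

Theorem~\ref{thm:core} makes no use of an embedding in $S^3$, but Theorem~\ref{thm:simplify} depends on an open book with disc pages. So our argument does not settle the question of \cite{BBD} in other manifolds, nor does it address the conversion to crossingless moves. It does suggest a stronger form of that question.

\begin{question}
Given a trivalent spine of a 3-manifold, is there a single polynomial, independent of the link, that bounds the number of arc moves between arc diagrams of isotopic links?
\end{question}

\end{document}
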